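\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=15cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\meas}{meas}

\title{Large Deviations for the Nodal Length of\\ Random Eigenfunctions on $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

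\begin{abstract}
We determine the exact exponential rate at which the nodal length of a random spherical harmonic of degree $\ell$ concentrates. For every sufficiently small $\eps>0$, a relative deviation of at least $\eps$ has probability $\exp(-\ell I(\eps)+o(\ell))$. The function $I$ is given by an explicit variational problem on the space of great circles; it is not convex, and $I(\eps)\sim64\eps/3$. A deficit of length is exponentially more likely than an excess. The proof rests on a structure theorem for arbitrary events of probability $e^{-O(\ell)}$: each of them carries a law, of nearly optimal entropy, under which the field is locally a deterministic eigenfunction plus a Gaussian wave. This theorem also reduces deviations of any size and sign to a deterministic minimization.
\end{abstract}

\begin{itemize}
\item \textbf{Keywords and Phrases:} Random Eigenfunctions, Nodal Length, Large Deviations, Gaussian Beams, Berry's Cancellation.
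\item \textbf{AMS Classification:} 60F10, 60G60, 35P20, 58J50.
\end{itemize}

\section{Introduction and Background}
Let $\cH_\ell$ be the space of real solutions of $\Delta_{S^2}f+\lambda^2f=0$, where $\lambda^2=\ell(\ell+1)$. The random spherical harmonic $T_\ell$ is the centred Gaussian element of $\cH_\ell$ with covariance $\E[T_\ell(x)T_\ell(x')]=P_\ell(x\cdot x')$, where $P_\ell$ is the Legendre polynomial. For nonzero $f\in\cH_\ell$ we write
\[
\mathcal Z(f)=\len\{x\in S^2:f(x)=0\},\qquad \cL(f)=\frac{\mathcal Z(f)}{\sqrt2\,\pi\lambda}.
\]
The length $\mathcal Z(f)$ is always of order $\lambda$, as conjectured by Yau (see \cite{DF}), and $\E[\cL(T_\ell)]=1$ by \cite{Ber}.

The typical fluctuations are well understood. Wigman \cite{W} proved that the variance of $\mathcal Z(T_\ell)$ is $\frac1{32}\log\ell+O(1)$, a small order due to the cancellation found by Berry \cite{Berry}. Marinucci, Rossi and Wigman \cite{MRW} showed that the centred length is asymptotically equivalent to a multiple of the sample trispectrum $\int H_4(T_\ell)$, and deduced a Central Limit Theorem. Todino \cite{T} obtained the variance, the reduction to the trispectrum and the Central Limit Theorem in shrinking caps. For the plane and for general manifolds, see \cite{NPR} and \cite{ST}.

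Much less is known about rare fluctuations. Macci, Rossi and Todino \cite{MRT} proved moderate deviation principles for the sphere and for shrinking caps, at scales slightly above the standard deviation. Macci, Rossi and Vidotto \cite{MRV} treated the torus, and raised the problem of large deviations for the nodal length in both models. Exponential concentration has been obtained for related quantities: the number of nodal domains \cite{NS}, zeros of Gaussian processes and trigonometric polynomials \cite{BDFZ,NZ}, and nodal intersections on the torus \cite{Ng}. Recently, Muirhead and Wigman \cite{MW} found the order of the logarithm of the deviation probability for the area of excursion sets at nonzero levels. These results bound the exponential rate, but do not identify it.

Our purpose is to identify the rate for the nodal length. The difficulty can be described as follows. The space $\cH_\ell$ has dimension $2\ell+1$, so an event of probability $e^{-a\ell}$ can affect every coefficient of $T_\ell$. Conditioned on such an event, the field has no evident reason to remain Gaussian, even on the scale of a wavelength. We show that only two mechanisms need to be considered. One redistributes the variance among great circles, and the other adds a deterministic eigenfunction. Because of Berry's cancellation, both change the length by an amount proportional to their cost, so their efficiencies have to be compared. Near the mean, the first is strictly more efficient.

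\section{Main Results}
All spheres and circles carry their uniform probability measure, and $\|\cdot\|$ is the $L^2$ norm. A point $p\in S^2$ labels the great circle $p^\perp$. The great circles through $x$ are labelled by $p\in x^\perp$, and their direction at $x$ is $\omega=p\times x$. We write $d_xp$ for the uniform measure on $x^\perp$ and $\theta$ for an angular coordinate on it.

A \emph{profile} is an even, continuous, strictly positive function $\sigma$ on $S^2$. It should be thought of as the variance carried by each great circle. We set
\[
\cE(\sigma)=\int_{S^2}(\sigma-1-\log\sigma)\,dp,\qquad
\tau_\sigma(x)=\frac{|\int_{x^\perp}\sigma\,e^{2i\theta}\,d_xp|}{\int_{x^\perp}\sigma\,d_xp},
\]
\[
\cF(\sigma)=\int_{S^2}\frac1\pi\int_0^\pi\sqrt{1+\tau_\sigma(x)\cos\phi}\;d\phi\,dx,\qquad
I(\eps)=\inf\{\cE(\sigma):\cF(\sigma)<1-\eps\}.
\]

\begin{thm}\label{rate}
There are $\eps_0,c,C>0$ such that, for $0<\eps<\eps_0$,
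\begin{equation}\label{main}
\lim_{\ell\to\infty}\frac1\ell\log\PP\big(|\cL(T_\ell)-1|\ge\eps\big)
=\lim_{\ell\to\infty}\frac1\ell\log\PP\big(\cL(T_\ell)\le1-\eps\big)=-I(\eps),
\end{equation}
\begin{equation}\label{slope}
\tfrac{64}3\eps-C\eps^{3/2}\le I(\eps)\le\tfrac{64}3\eps-c\eps^{3/2}.
\end{equation}
Moreover,
\begin{equation}\label{upper}
\lim_{\eps\to0}\frac1\eps\limsup_{\ell\to\infty}\frac1\ell\log\PP\big(\cL(T_\ell)\ge1+\eps\big)=-\infty.
\end{equation}
\end{thm}

The next result covers deviations of every size and sign. For a positive definite $2\times2$ matrix $\Gamma$ of trace $v$, for $y\in\mathbb R$ and $z\in\mathbb R^2$, and with $g$ standard Gaussian in $\mathbb R^2$, put
\[
\Phi(\Gamma;y,z)=\frac2{\sqrt{\pi v}}\,e^{-y^2/2v}\,\E|z+\Gamma^{1/2}g|.
\]
For a profile $\sigma$ and $h\in\cH_\ell$, define
\[
\Gamma_\sigma(x)=\int_{x^\perp}\sigma(p)\,\omega\otimes\omega\,d_xp,\qquad
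\cF_\ell(\sigma,h)=\int_{S^2}\Phi\big(\Gamma_\sigma;h,\nabla h/\lambda\big)\,dx .
\]
The eigenvalues of $\Gamma_\sigma$ are $v(1\pm\tau_\sigma)/2$, so that $\cF_\ell(\sigma,0)=\cF(\sigma)\le1$.

\begin{thm}\label{variational}
Let $\eta>0$.
\begin{itemize}
\item[(i)] For every profile $\sigma$ and every sequence $h_\ell\in\cH_\ell$ of bounded norm,
\[
\PP\big(|\cL(T_\ell)-\cF_\ell(\sigma,h_\ell)|<\eta\big)\ge\exp\big\{-\ell\big(\cE(\sigma)+\|h_\ell\|^2+o(1)\big)\big\}.
\]
\item[(ii)] Let $J_\ell$ be intervals with $\PP(\cL(T_\ell)\in J_\ell)\ge e^{-a\ell}$ for infinitely many $\ell$. Then there are a profile $\sigma$ and, for infinitely many of these $\ell$, functions $h_\ell\in\cH_\ell$ such that
\[
\cE(\sigma)+\|h_\ell\|^2\le a+\eta,\qquad \operatorname{dist}\big(\cF_\ell(\sigma,h_\ell),J_\ell\big)\le\eta .
\]
\end{itemize}
\end{thm}

Behind this principle is a statement about arbitrary rare events. Let $\Xi\cong SO(3)$ be the space of oriented orthonormal frames $\xi$, with its invariant probability measure, and let $x$ denote the base point of $\xi$. The frame identifies $T_xS^2$ with $\mathbb R^2$, and we set
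\[
f_\xi(t)=f\big(\exp_x(t/\lambda)\big),\qquad
k^\sigma_\xi(t)=\int_{x^\perp}\sigma(p)\cos(t\cdot\omega)\,d_xp,\qquad t\in\mathbb R^2 .
\]
For an even $\sigma\ge0$ in $L^2(S^2)$ and almost every $\xi$, let $G^\sigma_\xi$ be the centred stationary Gaussian field on $\mathbb R^2$ with covariance $k^\sigma_\xi$. For $\sigma=1$ this is Berry's random wave.

Let $\mu_\ell$ be laws on $\cH_\ell$ with means $h_\ell$. We call them \emph{locally Gaussian with symbol $\sigma$} if the following holds for all $t_1,\dots,t_d\in\mathbb Q^2$. The bounded Lipschitz distance between the law of $(f_\xi(t_j))_j$ under $\mu_\ell$ and the law of $((h_\ell)_\xi(t_j)+G_\xi^\sigma(t_j))_j$ tends to zero in $L^1(\Xi)$.

\begin{thm}\label{structure}
Let $\eta>0$, and let $A_\ell\subset\cH_\ell$ be Borel sets with $\PP(T_\ell\in A_\ell)\ge e^{-a\ell}$ for infinitely many $\ell$. Along a subsequence of these degrees there are laws $\mu_\ell$ carried by $A_\ell$, whose relative entropy with respect to the law of $T_\ell$ is at most $(a+\eta)\ell$, and which are locally Gaussian with some symbol $\sigma$. Their means satisfy
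\[
\cE(\sigma)+\limsup\|h_\ell\|^2\le a+\eta .
\]
\end{thm}

\subsection{Comparison with the Gaussian regime}
\begin{itemize}
\item The reduction to the trispectrum does not extend to large deviations. Adding a Gaussian beam of norm $\ell^{-1/8}$ has entropy cost $O(\ell^{3/4})$, yet it changes the mean of $\int H_4(T_\ell)$ by a quantity of order one.
\item The symmetry between the two tails is lost. By (\ref{slope}), $I$ is not convex, so it is not the Legendre transform of a limiting cumulant generating function.
\item We do not prove a large deviation principle on the whole line. For large deficits, and for the upper tail, Theorem \ref{variational} reduces the problem to a deterministic minimization over $\cH_\ell$, but we do not know that its value converges as $\ell\to\infty$. The constant $\eps_0$ is not computed, and shrinking caps are not treated.
\end{itemize}

\subsection{Plan of the paper}
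Section \ref{onproof} outlines the argument and states four intermediate propositions. Section \ref{aux} introduces the transforms which link covariances to functions on the space of great circles. The theorems and propositions are proved in Section \ref{proofs}, and three deterministic lemmas are deferred to Section \ref{tools}.

\subsection{Some conventions}
We put $n=2\ell+1$ and equip $\cH_\ell$ with the scalar product $\langle f,f'\rangle=n\int ff'$, whose norm is $|f|=\sqrt n\|f\|$. The law $\gamma$ of $T_\ell$ is then standard Gaussian. We have $f_\xi(t)=\langle f,e_{\xi,t}\rangle$ for unit vectors $e_{\xi,t}$. Schur's lemma and Bernstein's inequality for $P_\ell$ \cite[Theorem 7.3.3]{Sz} give, for fixed $t,t'$,
\begin{equation}\label{frame}
n\int_\Xi e_{\xi,t}\otimes e_{\xi,t}\,d\xi=\Id,\qquad
|\langle e_{\xi,t},e_{\xi',t'}\rangle|\le C\big(1+\ell\sin d(x,x')\big)^{-1/2}.
\end{equation}
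For real $t$, $f_\xi(t)$ stands for $f_\xi(t,0)$. Relative entropy is denoted by $D$, and $c_j=\binom{2j}j4^{-j}$. The symbol $o(1)$ refers to $\ell\to\infty$, with the profile fixed.

\section{On the proof of the main results}\label{onproof}
To prove Theorem \ref{structure}, we condition $T_\ell$ on the event and then reveal a very noisy copy of it, at a small cost in entropy. This is Eldan's stochastic localization \cite{El20}, in the form given by El Alaoui and Montanari \cite{EM}. Decompositions of this type underlie the theory of nonlinear large deviations \cite{CD,El18}. That theory asks for a gradient of low complexity, an assumption which already fails for the functional $\|f\|^2$. We show instead that the gradient of a local functional can be recovered from the noisy copy up to a linear term. This yields Stein's equation for the conditional law. The recovery step is reminiscent of the entropy estimates in \cite{La}.

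The next task is to pass from local laws to lengths. Let $N(\xi)$ be the number of zeros of $f_\xi$ in $[0,1)$. Crofton's formula reads
\begin{equation}\label{crofton}
\cL(f)=\sqrt2\,\pi\int_\Xi N(\xi)\,d\xi .
\end{equation}
For $1/\delta\in\mathbb N$, let $\Lambda_\delta(y,y')=\min(1,|y|/\delta^2,|y'|/\delta^2)$ if $yy'<0$, and $\Lambda_\delta(y,y')=0$ otherwise. The functional
\[
\cL_\delta(f)=\frac{\sqrt2\,\pi}\delta\int_\Xi\Lambda_\delta\big(f_\xi(0),f_\xi(\delta)\big)\,d\xi
\]
is Lipschitz for $\|\cdot\|$, uniformly in $\ell$.

\begin{prop}\label{approx}
Let $\mu_\ell$ be locally Gaussian with symbol $\sigma$, and suppose that $\cE(\sigma)\le A$ and $\E_{\mu_\ell}\|f\|^2\le A$. For $K$ larger than an absolute constant,
\begin{equation}\label{UI}
\limsup_\ell\E_{\mu_\ell}\int_\Xi N1_{N>K}\,d\xi\le C_AK\big(e^{-K/4}+(\cE(\sigma)/K)^{4/3}\big).
\end{equation}
Moreover $\limsup_\ell\E_{\mu_\ell}|\cL-\cL_\delta|\le\varpi_A(\delta)$, where $\varpi_A$ depends only on $A$ and tends to zero with $\delta$.
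\end{prop}

In Section \ref{aux} we attach a covariance operator $\Op(\sigma)$ to each profile. Let $\gamma_{\sigma,h}$ be the Gaussian law with mean $h$ and covariance $\Op(\sigma)$.

\begin{prop}\label{rice}
For every profile $\sigma$ and all $h_\ell\in\cH_\ell$, the laws $\gamma_{\sigma,h_\ell}$ are locally Gaussian with symbol $\sigma$, and $D(\gamma_{\sigma,h}|\gamma)\le\frac n2(\cE(\sigma)+\|h\|^2)$. For continuous $w$ on $S^2$, uniformly in $h$,
\begin{equation}\label{KR}
\sqrt2\,\pi\,\E_{\gamma_{\sigma,h}}\int_\Xi w(x)N(\xi)\,d\xi=\int_{S^2}w\,\Phi(\Gamma_\sigma;h,\nabla h/\lambda)\,dx+o(1)(1+\|h\|).
\end{equation}
\end{prop}

These propositions give Theorem \ref{variational}. Theorem \ref{rate} then follows from two further ones. The first bounds the effect of a shift, or of extreme values of the profile, by $0.046$ times the cost.

\begin{prop}\label{shift}
For every $\beta>0$ there is $b_0>0$ with the following property. Let $\sigma$ be a profile and let $\cE(\sigma)+\|h_\ell\|^2\le b\le b_0$. Put $\sigma'=\min(\max(\sigma,\frac12),100)$ and $\Delta_\ell=\cE(\sigma)-\cE(\sigma')+\|h_\ell\|^2$. Then
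\[
\cF(\sigma')-0.046\,\Delta_\ell-o(1)\le\cF_\ell(\sigma,h_\ell)\le1+\beta b+o(1).
\]
\end{prop}

The second shows that a smooth change of profile achieves the better ratio $3/64=0.046875$. We write $\mathsf d(\sigma)=1-\cF(\sigma)$.

\begin{prop}\label{local}
For small $\eps$ we have $I(\eps)\le\frac{64}3\eps-c\eps^{3/2}$. Let $\sigma$ be a profile with values in $[\frac12,100]$ and with $\cE(\sigma)$ small.
\begin{itemize}
\item[(a)] $\cE(\sigma)\ge\frac{64}3\mathsf d(\sigma)-C\cE(\sigma)^{3/2}$.
\item[(b)] If $\cE(\sigma)\le\frac{64}3\eps+A\eps^{3/2}$ and $\mathsf d(\sigma)\ge\eps-A\eps^{3/2}$, and $\eps$ is small in terms of $A$, then
$I(\eps)\le\cE(\sigma)+21.5\,(\eps-\mathsf d(\sigma))_+$.
\end{itemize}
\end{prop}

\section{Auxiliary functions}\label{aux}
Let $\cR\varphi(x)=\int_{x^\perp}\varphi\,d_xp$ be the Funk transform, which is self-adjoint on $L^2(S^2)$. Put $\hat\varphi(x)=\int_{x^\perp}\varphi\,e^{2i\theta}d_xp$; its modulus does not depend on the choice of $\theta$.

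\begin{lem}\label{funk}
We have $\|\cR^2\varphi\|_\infty\le C\|\varphi\|_3$ and $\|\cR\varphi\|_3\le C\|\varphi\|$. For real $\varphi$, $\int|\hat\varphi|^2=\int\varphi\,\cK\varphi$, where $\cK$ is a self-adjoint convolution operator with $0\le\cK\le\frac38$ and $|\cK\varphi|\le\cR^2|\varphi|$.
\end{lem}

\begin{proof}
Let $M_\theta$ be the average over circles of radius $\theta$. If $x$ is uniform and $p,p'$ is a uniform pair in $x^\perp$ at angle $\theta$, then $p,p'$ is a uniform pair in $S^2$ at distance $\theta$. Hence
\[
\cR^2=\frac1\pi\int_0^\pi M_\theta\,d\theta,\qquad \cK=\frac1\pi\int_0^\pi\cos2\theta\,M_\theta\,d\theta .
\]
The kernel of $\cR^2$ is $2/(\pi\sin d)\in L^{3/2}$. Thus $\cR^2$ maps $L^3$ to $L^\infty$ and $L^{3/2}$ to $L^3$, and the latter bound gives $\cR:L^2\to L^3$. Finally, $P_L(\cos\theta)=\sum_{j=0}^Lc_jc_{L-j}\cos(L-2j)\theta$. So $\cK$ acts on $\cH_L$ as $c_{L/2-1}c_{L/2+1}\le c_0c_2=\frac38$ for even $L\ge2$, and as zero otherwise.
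\end{proof}

For $p\in S^2$ choose orthonormal vectors $u_1,u_2$ with $u_1\times u_2=p$, and let $\mathbf w=u_1+iu_2$. The Gaussian beam $B_p(x)$ is the positive multiple of $(x\cdot\mathbf w)^\ell$ with $\|B_p\|=1$. Let $\Pi_p=\Pi_{-p}$ be the projection of $\cH_\ell$ onto the plane spanned by its real and imaginary parts. Schur's lemma gives $\frac n2\int\Pi_p\,dp=\Id$. For an even function $\sigma$ and a symmetric operator $\Sigma$, set
\[
\Op(\sigma)=\frac n2\int\sigma(p)\Pi_p\,dp,\qquad\check\Sigma(p)=\frac12\tr(\Sigma\Pi_p).
\]
Jensen's inequality gives, for convex $F$, the Berezin--Lieb inequalities \cite{Li}
\begin{equation}\label{BL}
\int F(\check\Sigma)\le\frac1n\tr F(\Sigma),\qquad\frac1n\tr F(\Op\sigma)\le\int F(\sigma).
\end{equation}
Parts (a) and (c) of the next lemma are classical in substance (compare \cite{Gu}).

\begin{lem}\label{symbol}
\begin{itemize}
\item[(a)] If $\sigma$ is even and continuous, then $\langle\Op(\sigma)e_{\xi,t},e_{\xi,t'}\rangle\to k_\xi^\sigma(t-t')$, uniformly in $\xi$ and locally uniformly in $t,t'$.
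\item[(b)] If $\|\Sigma_\ell\|_\HS^2=O(n)$ and $\check\Sigma_\ell\to\sigma$ weakly in $L^2$, then $\langle\Sigma_\ell e_{\xi,t},e_{\xi,t'}\rangle\to k^\sigma_\xi(t-t')$ strongly in $L^2(\Xi)$.
\item[(c)] If $w$ is continuous then, uniformly in $h\in\cH_\ell$,
\[
\int w\,\big(h^2+|\nabla h|^2/\lambda^2\big)\le\big(2\|\cR w\|_\infty+o(1)\big)\|h\|^2 .
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) With $x_t=\exp_x(t/\lambda)$, the scalar product equals $\int\sigma(p)\operatorname{Re}[B_p(x_t)\overline{B_p(x_{t'})}]\,dp$. The part $|p\cdot x|>\frac12$ is exponentially small. On the rest, $B_p(x_t)/B_p(x)\to\exp(t\cdot\mathbf w/x\cdot\mathbf w)$ uniformly, and this limit equals $e^{it\cdot\omega}$ when $p\in x^\perp$. The claim follows because $|B_p(x)|^2dp$, which is proportional to $(1-(p\cdot x)^2)^\ell dp$, is a probability measure converging to $d_xp$.

(b) As a representation of $SO(3)$, the space of symmetric operators on $\cH_\ell$ is the sum of one copy of each $\cH_L$, for even $L\le2\ell$. The equivariant map $\sigma\mapsto(\Op\sigma)^{\vee}$ has kernel $\frac n2(\cos^{4\ell}\frac d2+\sin^{4\ell}\frac d2)$, so for fixed even $L$ it acts on $\cH_L$ as a scalar tending to $1$. The degree $L$ component of $\Sigma_\ell$ is therefore $\Op(\sigma_{\ell,L})$, where $\sigma_{\ell,L}$ tends to the degree $L$ component of $\sigma$. By (a), the claim holds for each component.

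It remains to control the components of high degree, uniformly in $\ell$. Consider the equivariant map $\mathcal T:\Sigma\mapsto\langle\Sigma e_{\xi,t},e_{\xi,t'}\rangle$, from all operators with the norm $n^{-1/2}\|\cdot\|_\HS$ into $L^2(\Xi)$. The kernel of $\mathcal T\mathcal T^*$ is $n\langle e_{\xi,t},e_{\xi',t}\rangle\langle e_{\xi,t'},e_{\xi',t'}\rangle$, which is at most $C/\sin d(x,x')$ in modulus by (\ref{frame}). Its part with $\sin d<\delta$ has operator norm $O(\delta)$. The remaining part is invariant and has Hilbert--Schmidt norm $O(1/\delta)$. Its singular values in degree $L$ have multiplicity at least $2L+1$, so they are $O(\delta^{-1}L^{-1/2})$. Thus the norm of $\mathcal T$ in degrees above $L$ tends to zero as $L\to\infty$. Since $\sigma\mapsto k^\sigma$ is bounded in $L^2$, (b) follows.

(c) By density we may assume that $w$ is a polynomial. Let $\Sigma$ be defined by $\langle\Sigma h,h\rangle=n\int wh^2$. It involves only finitely many degrees $L$, and $\check\Sigma(p)=\int w|B_p|^2\to\cR w(p)$. As in (b), $\Sigma=\Op(w_\ell)$ with $w_\ell\to\cR w$ uniformly, and $\|\Op(w_\ell)\|_{\rm op}\le\|w_\ell\|_\infty$. To conclude, use $\int w|\nabla h|^2=\int(\lambda^2w+\frac12\Delta w)h^2$.
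\end{proof}

\section{Proof of the main results}\label{proofs}
\subsection{Proof of Theorem \ref{structure} (Local Gaussianity)}
The entropy inequality, applied to $|f|^2/4$, shows that every law $\mu$ on $\cH_\ell$ satisfies
\begin{equation}\label{moment}
\E_\mu|f|^2\le4D(\mu|\gamma)+2n .
\end{equation}
Let $X$ have the law $\nu=\gamma(\,\cdot\,|A_\ell)$. Then $D(\nu|\gamma)\le a\ell$ and $\E|X|^2\le Cn$. Let $Y_s=sX+\mathsf B_s$, where $\mathsf B$ is an independent Brownian motion in $\cH_\ell$, and let $(\cG_s)$ be the filtration of $Y$. Denote by $\nu_s$ the law of $X$ given $\cG_s$, and by $h_s$ and $\Sigma_s$ its mean and covariance. We use two standard facts (see \cite{El20,EM}):
\begin{equation}\label{SL}
\E D(\nu_s|\gamma)\le D(\nu|\gamma)+\frac s2\E|X|^2,\qquad\int_0^\infty\E\|\Sigma_s\|_\HS^2\,ds\le\E|X|^2 .
\end{equation}
The first is the bound on the mutual information of a Gaussian channel. The second holds because $h_s$ is a martingale with diffusion matrix $\Sigma_s$.

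A \emph{test family} is a map $u_\xi=\sum_{j=1}^dk_je_{\xi,t_j}$ with $k_j\in\mathbb Q$ and $t_j\in\mathbb Q^2$. There are countably many.

\begin{lem}\label{key}
There is a subsequence of degrees along which, for all $s>0$ outside a countable set and for every test family,
\[
\E\int_\Xi\Big|\E\big[e^{i\langle X-h_s,u_\xi\rangle}\,\big|\,\cG_s\big]-e^{-\langle\Sigma_su_\xi,u_\xi\rangle/2}\Big|\,d\xi\longrightarrow0 .
\]
\end{lem}

\begin{proof}
Let $r$ be an independent uniform variable on $[0,1]$, which we adjoin to every $\cG_s$. For each test family, the functions
\[
\Theta_\ell(s)=\frac1n\E|h_s|^2+\E\int_\Xi\big|\E[e^{ir\langle X,u_\xi\rangle}|\cG_s]\big|^2d\xi
\]
are nondecreasing and uniformly bounded. By Helly's theorem they converge pointwise along one subsequence, for all test families. Fix $s$ at which all the limits are continuous. For a given family, we then have
\[
\epsilon(\delta):=\lim_\ell\big(\Theta_\ell(s+\delta)-\Theta_\ell(s)\big)\longrightarrow0\qquad\text{as }\delta\downarrow0 .
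\]

Write $\kappa=\langle u_\xi,u_{\xi'}\rangle$. For a bounded complex function $V$ on $\Xi$, set
\[
S_V=n\int V(\xi)u_\xi\,d\xi,\qquad Q_V=n\int V(\xi)\,u_\xi\otimes u_\xi\,d\xi .
\]
From (\ref{frame}) we get $n\int u_\xi\otimes u_\xi\,d\xi\le C\,\Id$, hence $n\int\kappa^2d\xi'\le C$, and
\begin{equation}\label{bounds}
|S_V|^2+\|Q_V\|_\HS^2\le Cn\|V\|^2,\qquad\|Q_V\|_{\rm op}\le C\|V\|_\infty,\qquad n^2\iint|\kappa|^3=O(\sqrt n).
\end{equation}
Let $b(\xi)$ be any $\cG_s$-measurable complex function with $|b|\le1$. Put
\[
W=X-h_s,\qquad V(\xi)=b(\xi)e^{ir\langle X,u_\xi\rangle},\qquad V_0=\E[V|\cG_s].
\]
For $\delta>0$, the new observation is $Z=(Y_{s+\delta}-Y_s)/\delta=X+\delta^{-1/2}G$, where $G$ is standard Gaussian and independent of $(X,\cG_s)$. Define
\[
M(\xi)=\exp\Big(\frac{ir\langle G,u_\xi\rangle}{\sqrt\delta}+\frac{r^2|u_\xi|^2}{2\delta}\Big),\qquad M_2(\xi)=M(\xi)-1-\frac{ir\langle G,u_\xi\rangle}{\sqrt\delta}.
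\]
The product $VM$ depends on $X$ and $G$ only through $Z$, so it is $\cG_{s+\delta}$-measurable. With respect to $G$, the variables $M-1$ and $M_2$ are centred. Their covariances between $\xi$ and $\xi'$ are $e^{r^2\kappa/\delta}-1=O_\delta(|\kappa|)$ and $e^{r^2\kappa/\delta}-1-r^2\kappa/\delta=O_\delta(\kappa^2)$, respectively. Hence
\begin{equation}\label{decode}
\E\|Q_{VM}-Q_V\|_\HS^2+\E|S_{VM_2}|^2\le C_\delta\,n^2\iint|\kappa|^3=o(n).
\end{equation}

\emph{Step 1.} Since $Q_{VM}$ is $\cG_{s+\delta}$-measurable, (\ref{decode}) gives $\E\|Q_V-\E[Q_V|\cG_{s+\delta}]\|_\HS^2=o(n)$. By (\ref{bounds}) and the orthogonality of martingale increments,
\[
\E\big\|\E[Q_V|\cG_{s+\delta}]-Q_{V_0}\big\|_\HS^2\le Cn\big(\Theta_\ell(s+\delta)-\Theta_\ell(s)\big).
\]
Letting $\ell\to\infty$ and then $\delta\to0$, we obtain
\begin{equation}\label{step1}
\E\|Q_V-Q_{V_0}\|_\HS^2=o(n).
\end{equation}

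\emph{Step 2.} Fix $\delta$ again, and set
\[
R=S_V-irQ_{V_0}W,\qquad U=S_{VM}-irQ_{V_0}(Z-h_s).
\]
The vector $U$ is $\cG_{s+\delta}$-measurable, and $\E|R|^2\le Cn$ with $C$ independent of $\delta$. Moreover
\[
U-R=S_{VM_2}+ir\delta^{-1/2}(Q_V-Q_{V_0})G ,
\]
so $\E|U-R|^2=o(n)$ by (\ref{decode}) and (\ref{step1}). Extending the scalar product bilinearly, we find
\[
\E\langle W,R\rangle=\E\langle W,U\rangle+o(n)=\E\langle h_{s+\delta}-h_s,U\rangle+o(n).
\]
Therefore $\limsup\frac1n|\E\langle W,R\rangle|\le C\sqrt{\epsilon(\delta)}$ for every $\delta$, and this limit is zero.

\emph{Step 3.} Let $\chi_\xi$ be the conditional characteristic function of $\langle W,u_\xi\rangle$, and let $v_\xi=\langle\Sigma_su_\xi,u_\xi\rangle$. By the definition of $R$,
\[
\frac1n\E\langle W,R\rangle=-i\,\E\int_\Xi b(\xi)e^{ir\langle h_s,u_\xi\rangle}\big(\chi_\xi'(r)+rv_\xi\chi_\xi(r)\big)\,d\xi .
\]
We are free to choose the argument of $b$, so $\E\int|\chi_\xi'(r)+rv_\xi\chi_\xi(r)|\,d\xi\to0$. Differentiating $e^{r^2v_\xi/2}\chi_\xi(r)$ in $r$ shows that
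\[
|\chi_\xi(1)-e^{-v_\xi/2}|\le\int_0^1|\chi_\xi'(r)+rv_\xi\chi_\xi(r)|\,dr ,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
By (\ref{SL}) and Fatou's lemma, we can choose $s$ arbitrarily small such that Lemma \ref{key} applies and $\E\|\Sigma_s\|_\HS^2=O(n)$ along a further subsequence. We take $s$ so small that $\E D(\nu_s|\gamma)\le(a+\eta/2)\ell$. By Markov's inequality, the event $D(\nu_s|\gamma)\le(a+\eta)\ell$ has probability bounded away from zero.

We may therefore select, for each large $\ell$, one realization $\mu_\ell$ of $\nu_s$ in this event with the following two properties. Its covariance satisfies $\|\Sigma_\ell\|_\HS^2=O(n)$, and the integral in Lemma \ref{key} tends to zero for every test family. The law $\mu_\ell$ is carried by $A_\ell$.

By (\ref{BL}), $\check\Sigma_\ell$ is bounded in $L^2$; let $\sigma$ be its weak limit along a subsequence. Gaussian laws maximize entropy for a given covariance, so
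\[
D(\mu_\ell|\gamma)\ge\frac12|h_\ell|^2+\frac12\tr(\Sigma_\ell-\Id-\log\Sigma_\ell)\ge\frac n2\big(\|h_\ell\|^2+\cE(\check\Sigma_\ell)\big).
\]
The weak lower semicontinuity of $\cE$ gives the last inequality of the theorem.

By Lemma \ref{symbol}(b), the covariances of the variables $f_\xi(t_j)$ converge in $L^2(\Xi)$ to those of $G_\xi^\sigma$. Every subsequence thus has a further one along which, for almost every $\xi$, these covariances converge and the centred characteristic functions converge at rational points. The centred laws are then tight, and they converge to the law of $(G^\sigma_\xi(t_j))_j$. The bounded Lipschitz distance is bounded and translation invariant, so $\mu_\ell$ is locally Gaussian.
\end{proof}

\subsection{Proof of Theorem \ref{variational} (Variational principle)}
\begin{proof}[Proof of Theorem \ref{variational} assuming Propositions \ref{approx} and \ref{rice}]
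(i) Let $\mu=\gamma_{\sigma,h_\ell}$. By (\ref{crofton}) and (\ref{KR}), $\E_\mu\cL=\cF_\ell(\sigma,h_\ell)+o(1)$. The Gaussian Poincar\'e inequality shows that $\cL_\delta$ has variance $O_{\delta,\sigma}(1/n)$ under $\mu$. By Proposition \ref{approx}, the event $A=\{|\cL-\cF_\ell(\sigma,h_\ell)|<\eta\}$ therefore satisfies $\mu(A)\to1$. The claim follows from the entropy inequality
\[
-\log\gamma(A)\le\frac{D(\mu|\gamma)+\log2}{\mu(A)} .
\]

(ii) Apply Theorem \ref{structure} to $\{\cL\in J_\ell\}$, with $\eta/2$ in place of $\eta$. We get laws $\mu_\ell$, means $h_\ell$ and a symbol $\sigma$, and $\E_{\mu_\ell}\cL$ lies in the closure of $J_\ell$. Let $\sigma_j$ be the image of $\sigma$ under the heat semigroup at time $1/j$. It is a profile, $\cE(\sigma_j)\le\cE(\sigma)$, and $\sigma_j\to\sigma$ in $L^2$.

By (\ref{moment}), Proposition \ref{approx} applies to $\mu_\ell$ and to $\mu_\ell'=\gamma_{\sigma_j,h_\ell}$, with one constant $A$ independent of $j$. Thus
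\[
\limsup_\ell|\E_{\mu_\ell}\cL-\cF_\ell(\sigma_j,h_\ell)|\le2\varpi_A(\delta)+\limsup_\ell|\E_{\mu_\ell}\cL_\delta-\E_{\mu_\ell'}\cL_\delta| .
\]
Both sequences are locally Gaussian with the same means, and $k^{\sigma_j}\to k^\sigma$ in $L^2(\Xi)$. For fixed $\delta$, the last term therefore tends to zero as $j\to\infty$. It suffices to choose $\delta$ small and then $j$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
The variance of $G^\sigma_\xi(t)$ is $v(x)=\cR\sigma(x)$. Let $B=\{\sigma\le2e^{-K/2}\}$. For $K\ge8$ we have $\meas B\le4\cE(\sigma)/K$. If $v(x)\le e^{-K/2}$, then $\cR1_B(x)\ge\frac12$. By Lemma \ref{funk},
\begin{equation}\label{smallv}
\meas\{v\le e^{-K/2}\}\le4\int1_B\,\cR^21_B\le C(\cE(\sigma)/K)^{4/3}.
\end{equation}
Local Gaussianity gives, for rational $t$ and for $\rho,v_0>0$,
\begin{equation}\label{ball}
\limsup_\ell\int_{\{v>v_0\}}\mu_\ell\big(|f_\xi(t)|\le\rho\big)\,d\xi\le C\rho/\sqrt{v_0}.
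\end{equation}
Let $f^*$ be the function of Lemma \ref{zeros}, so that $\E\meas\{f^*>L\}\le C_AL^{-2}$. The inequality $|f_\xi(0)|\le e^{-K}f^*(\xi)$ forces either $f^*(\xi)>e^{K/2}$ or $|f_\xi(0)|\le e^{-K/2}$. Hence (\ref{UI}) follows from Lemma \ref{zeros}(b), (\ref{smallv}), and (\ref{ball}) with $\rho=v_0=e^{-K/2}$.

For the second claim, the invariance of $d\xi$ under the geodesic flow gives $\cL_\delta=\sqrt2\pi\int N_\delta\,d\xi$, where
\[
N_\delta(\xi)=\sum_{0\le j<1/\delta}\Lambda_\delta\big(f_\xi(j\delta),f_\xi((j+1)\delta)\big)\le N(\xi).
\]
If $[j\delta,(j+1)\delta]$ contains two zeros, counted with multiplicity, then $|f_\xi(j\delta)|\le C\delta^2f^*(\xi)$ by Lemma \ref{zeros}(a). Thus $N_\delta=N$ outside the set
\[
E_\delta=\{\xi:\ |f_\xi(j\delta)|\le C\delta^2(1+f^*(\xi))\text{ for some }0\le j\le1/\delta\}.
\]
It follows that $0\le\cL-\cL_\delta\le\sqrt2\pi(\int N1_{N>K}+K\meas E_\delta)$. By (\ref{ball}), for $L\ge1$,
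\[
\limsup_\ell\E\meas E_\delta\le C_AL^{-2}+\meas\{v\le v_0\}+CL\delta/\sqrt{v_0}.
\]
We now choose $K$, then $L$ and $v_0$, and finally $\delta$. By (\ref{UI}) and (\ref{smallv}), all these choices depend only on $A$ and on the required accuracy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rice}]
The first two claims follow from Lemma \ref{symbol}(a) and (\ref{BL}). For real $t,t'$, the covariances in that lemma are bounded trigonometric polynomials with frequencies in $[-1,1]$. Their derivatives of each order are therefore bounded, and converge as well.

Let $u$ be the first vector of $\xi$. The pair $(f_\xi(0),f_\xi'(0))$ has mean $(h,u\cdot\nabla h/\lambda)$, and its covariance converges uniformly to the nondegenerate matrix $\operatorname{diag}(v,u\cdot\Gamma_\sigma u)$. By Rice's formula \cite[Chapter 3]{AW}, the density of zeros of $f_\xi$ at $t=0$ is
\[
\frac{e^{-h^2/2v}}{\sqrt{2\pi v}}\,\E\big|u\cdot(\nabla h/\lambda+\Gamma_\sigma^{1/2}g)\big|+o(1)\big(1+|\nabla h|/\lambda\big).
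\]
The average over $u$ of the main term is $\Phi/(\sqrt2\pi)$. Formula (\ref{KR}) follows from the invariance of $d\xi$ under the geodesic flow and the uniform continuity of $w$.
\end{proof}

\subsection{Proof of Theorem \ref{rate} (Exact rate)}
\begin{proof}[Proof of Theorem \ref{rate} assuming Propositions \ref{shift} and \ref{local}]
Theorem \ref{variational}(i), with $h_\ell=0$, gives
\[
\liminf_\ell\frac1\ell\log\PP(\cL\le1-\eps)\ge-I(\eps).
\]
Suppose that $\PP(\cL\le1-\eps)\ge e^{-a\ell}$ infinitely often, for some $a<I(\eps)$. Take $0<\eta<\eps^2$, and let $\sigma,h_\ell$ be given by Theorem \ref{variational}(ii). In the notation of Proposition \ref{shift}, let $\Delta\ge0$ be a limit point of $\Delta_\ell$. Then
\begin{equation}\label{two}
\cE(\sigma')+\Delta\le a+\eta,\qquad\mathsf d(\sigma')\ge\eps-\eta-0.046\,\Delta .
\end{equation}
Proposition \ref{local}(a) yields
\begin{equation}\label{chain}
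a+\eta\ge\tfrac{64}3\eps+\big(1-\tfrac{64}3\cdot0.046\big)\Delta-C\eps^{3/2}.
\end{equation}
The coefficient of $\Delta$ is positive and $a\le\frac{64}3\eps$, so $\Delta=O(\eps^{3/2})$. Proposition \ref{local}(b) now applies to $\sigma'$. Since $21.5\cdot0.046<1$,
\[
I(\eps)\le\cE(\sigma')+21.5(\eta+0.046\,\Delta)\le a+23\eta .
\]
For small $\eta$ this contradicts $a<I(\eps)$. We have proved the second equality in (\ref{main}).

Next, let $\sigma$ be a profile with $\cF(\sigma)<1-\eps$ and $\cE(\sigma)\le22\eps$. Proposition \ref{shift} with $h_\ell=0$ gives (\ref{two}), and hence (\ref{chain}), with $a=\cE(\sigma)$ and $\eta=0$. This proves the lower bound in (\ref{slope}). The upper bound is part of Proposition \ref{local}.

Finally, fix $A>0$ and apply Proposition \ref{shift} with $\beta=1/(2A)$. If $\eps$ is small and $\PP(\cL\ge1+\eps)\ge e^{-A\eps\ell}$ infinitely often, then Theorem \ref{variational}(ii) gives $\eps-\eta\le\beta(A\eps+\eta)$ for all small $\eta$. This is false, which proves (\ref{upper}). The first equality in (\ref{main}) follows from (\ref{upper}) and (\ref{slope}).
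\end{proof}

In the next two proofs, $\Gamma_0=\frac12\Id$ and $\mathcal D$ is the convex set of symmetric matrices with eigenvalues in $[\frac18,101]$. On $\mathcal D$ the function $\Phi$ is smooth and even in $(y,z)$, and both $\Phi$ and $\partial_\Gamma\Phi$ are $O(1+|z|)$. Also, $\Phi(\,\cdot\,;0,0)$ has a maximum at $\Gamma_0$. Writing $q=y^2+|z|^2$, and treating $q\le1$ and $q\ge1$ separately, we obtain
\begin{equation}\label{dPhi}
|\partial_\Gamma\Phi(\Gamma;y,z)-\partial_\Gamma\Phi(\Gamma;0,0)|\le Cq,\qquad|\partial_\Gamma\Phi(\Gamma;0,0)|\le C|\Gamma-\Gamma_0| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{shift}]
\emph{Step 1: large values of $\sigma$.} Let $\sigma_+=(\sigma-100)_+$ and $\tilde h=h_\ell+\Op(\sigma_+)^{1/2}T_\ell$. As $\Op$ is linear, $\gamma_{\sigma,h_\ell}$ is the average of the laws $\gamma_{\sigma-\sigma_+,\tilde h}$. By (\ref{KR}),
\[
\E\,\cF_\ell(\sigma-\sigma_+,\tilde h)=\cF_\ell(\sigma,h_\ell)+o(1),\qquad\E\|\tilde h\|^2=\|h_\ell\|^2+\int\sigma_+ .
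\]
Both random variables have variance $O_\sigma(1/n)$, by the Poincar\'e inequality. We can thus fix a realization of $\tilde h$ for which both are within $o(1)$ of their means. Since $\cE(\sigma)-\cE(\sigma-\sigma_+)\ge0.99\int\sigma_+$, passing to $(\sigma-\sigma_+,\tilde h)$ multiplies $\Delta_\ell$ and $b$ by at most $1/0.99$, up to $o(1)$. It is therefore enough to treat $\sigma\le100$, with $0.045$ in place of $0.046$.

\emph{Step 2: small values of $\sigma$.} Write $h=h_\ell$, and set
\[
\sigma_-=\sigma'-\sigma\ge0,\qquad m=\cR|\sigma-1|,\qquad m_-=\cR\sigma_-\le m,\qquad q=h^2+|\nabla h|^2/\lambda^2 .
\]
We have $\int\sigma_-\le\cE(\sigma)-\cE(\sigma')$ and $\|\sigma-1\|_3^3\le Cb$. Lemma \ref{funk} gives $\|\cR m\|_\infty\le Cb^{1/3}$. Hence, by Lemma \ref{symbol}(c),
\begin{equation}\label{mq}
\int m_-m=\int\sigma_-\,\cR m\le Cb^{1/3}\Delta_\ell,\qquad\int mq\le Cb^{1/3}\Delta_\ell+o(1).
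\end{equation}
We omit the arguments $(h,\nabla h/\lambda)$ of $\Phi$. On the set $\{m_-\le\frac18\}$, both $\Gamma_\sigma$ and $\Gamma_{\sigma'}$ belong to $\mathcal D$, and (\ref{dPhi}) gives
\[
|\Phi(\Gamma_\sigma)-\Phi(\Gamma_{\sigma'})|\le Cm_-(m+q).
\]
On $B=\{m_->\frac18\}$ we have $\Phi(\Gamma_{\sigma'})\le C(1+q)\le Cm_-(m+q)$. Consequently,
\begin{equation}\label{step2}
\cF_\ell(\sigma,h)=\cF_\ell(\sigma',h)+\int_B\Phi(\Gamma_\sigma)+O(b^{1/3}\Delta_\ell)+o(1).
\end{equation}
The integral over $B$ is nonnegative. To bound it from above, use (\ref{KR}) with $w=64m_-^2\wedge1\ge1_B$. By (\ref{mq}), $\int w\le Cb^{4/3}$. We have $wN\le Kw+N1_{N>K}$, and we apply (\ref{UI}) with $K=8\log(1/b)$. This gives
\begin{equation}\label{onB}
0\le\int_B\Phi(\Gamma_\sigma)\le Cb^{4/3}\log(1/b)+o(1).
\end{equation}

\emph{Step 3: the shift.} We have $|\Gamma_{\sigma'}-\Gamma_0|\le Cm$. By (\ref{dPhi}) and (\ref{mq}),
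\[
\cF_\ell(\sigma',h)-\cF(\sigma')=\cF_\ell(1,h)-1+O(b^{1/3}\Delta_\ell)+o(1).
\]
Combine this with (\ref{step2}), (\ref{onB}) and Lemma \ref{plane}. Since $2/45<0.045$, $\|h\|^2\le\Delta_\ell\le b$ and $\cF(\sigma')\le1$, both inequalities follow when $b_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We use the expansion $\frac1\pi\int_0^\pi\sqrt{1+\tau\cos\phi}\,d\phi=1-\tau^2/16+O(\tau^4)$. For $\sigma(p)=1+tP_2(p_3)$ we have
\[
\tau_\sigma(x)=\frac{\frac38|t|(1-x_3^2)}{1-\frac t2P_2(x_3)},\qquad
\mathsf d(\sigma)=\frac{3t^2}{640}-\frac{3t^3}{2240}+O(t^4),\qquad
\cE(\sigma)=\frac{t^2}{10}-\frac{2t^3}{105}+O(t^4).
\]
Thus $\cE(\sigma)-\frac{64}3\mathsf d(\sigma)=t^3/105+O(t^4)$. Taking $t<0$ proves the upper bound on $I$.

(a) Let $b=\cE(\sigma)$, $\varphi=\sigma-1$ and $\psi=\frac83\cK\varphi$. Put $P=\int\varphi\psi$ and $Q=\int\psi^2$. We have $\|\varphi\|^2\le Cb$, and Lemma \ref{funk} gives
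\[
Q\le P,\qquad\|\psi\|_\infty\le Cb^{1/3},\qquad\|\psi\|_3+\big\|\cR|\varphi|\big\|_3\le Cb^{1/2}.
\]
Since $\tau_\sigma=|\hat\varphi|/(1+\cR\varphi)$, we can write
\begin{equation}\label{taylor}
1-\Phi(\Gamma_\sigma;0,0)=\tfrac1{16}|\hat\varphi|^2+\mathcal O(\Gamma_\sigma),
\end{equation}
where $\mathcal O$ is smooth on $\mathcal D$ and vanishes to third order at $\Gamma_0$. Hence $\mathsf d(\sigma)=\frac3{128}P+O(b^{3/2})$. Convexity gives $\sigma-1-\log\sigma\ge\psi\varphi+\psi+\log(1-\psi)$, and so
\begin{equation}\label{dual}
\cE(\sigma)\ge P-\tfrac12Q-Cb^{3/2}\ge\tfrac{64}3\mathsf d(\sigma)+\tfrac12(P-Q)-Cb^{3/2}.
\end{equation}
This proves (a).

(b) We may assume $\mathsf d(\sigma)\le\eps$. The hypotheses and (\ref{dual}) show that $P$ and $Q$ both equal $\frac{128}3\eps+O_A(\eps^{3/2})$. Consider the profiles $\sigma_t=\sigma+t\psi$ for $0\le t\le\eps^{1/4}$. Their values lie in $[\frac14,101]$, and $\|\sigma_t-1\|^2=O(\eps)$. Using $\|\psi\|_\infty=O(\eps^{1/3})$ and (\ref{taylor}), we find
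\begin{align*}
\frac d{dt}\cE(\sigma_t)&=\int\psi\,(\sigma_t-1)+O(\eps^{4/3})=\tfrac{128}3\eps+O_A(\eps^{5/4}),\\
\frac d{dt}\mathsf d(\sigma_t)&=\tfrac18\int\psi\,\cK(\sigma_t-1)+O(\eps^{4/3})=\tfrac3{64}Q+O(\eps^{5/4})=2\eps+O_A(\eps^{5/4}).
\end{align*}
Along this path $\mathsf d$ increases by at least $\eps^{5/4}$, so it passes the value $\eps$. The ratio of the two derivatives is at most $21.5$ for small $\eps$, and (b) follows.
\end{proof}

\section{Technical tools}\label{tools}
The first lemma expresses the fact that a cluster of zeros makes a band-limited function small. This idea is also used in \cite{NZ}.

\begin{lem}\label{zeros}
For nonzero $f\in\cH_\ell$, let $f^*(\xi)=\int_{\mathbb R}|f_\xi(t)|(1+t^2)^{-1}dt$.
\begin{itemize}
\item[(a)] $\|f^*\|_{L^2(\Xi)}\le\pi\|f\|$, and $|f_\xi^{(k)}(t)|\le C3^k(1+t^2)f^*(\xi)$ for all $k\ge0$ and $t\in\mathbb R$.
\item[(b)] If $K$ is larger than an absolute constant, then
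\[
\int_\Xi N1_{N>K}\,d\xi\le2K\meas\{\xi:|f_\xi(0)|\le e^{-K}f^*(\xi)\}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) The first bound is Minkowski's inequality. The frequencies of $f_\xi$ lie in $[-1,1]$. Hence $f_\xi=f_\xi*\varrho$, where the Fourier transform of $\varrho$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The second bound follows from $|\varrho^{(k)}(t)|\le C3^k(1+t^2)^{-1}$.

(b) Let $E$ be the set on the right. Suppose that an interval of length $L\ge1$ contains $0$ and $k\ge KL$ zeros of $f_\xi$. The remainder formula for polynomial interpolation gives
\[
|f_\xi(0)|\le C\frac{(3L)^k}{k!}(1+L^2)f^*(\xi)\le e^{-K}f^*(\xi),
\]
so $\xi\in E$.

Let $\xi_j$ be the frame transported by a distance $j/\lambda$ along the geodesic of $\xi$. For almost every $\xi$, $f_\xi$ has at most $2\ell$ zeros in each period $2\pi\lambda$. If $2^J\ge2\pi\lambda$, it thus has at most $2^J$ zeros in $[0,2^J)$. Consider the maximal dyadic subintervals of $[0,2^J)$, of length at least one, which have more than $K$ zeros per unit length. They are disjoint, and they cover every $[j,j+1)$ with $N(\xi_j)>K$. By maximality, each has at most $2K$ zeros per unit length. Every integer $j$ in one of them satisfies $\xi_j\in E$. Therefore
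\[
\sum_{0\le j<2^J}N(\xi_j)1_{N(\xi_j)>K}\le2K\sum_{0\le j<2^J}1_E(\xi_j),
\]
and it remains to integrate in $\xi$.
\end{proof}

For a plane wave, $h^2+|\nabla h|^2/\lambda^2$ is constant. The next estimate says that an eigenfunction of small norm resembles a plane wave in this respect, wherever it is not small. It is a spherical analogue of bilinear null form estimates such as those in \cite{OT}.

\begin{lem}\label{null}
If $h\in\cH_\ell$ and $q=h^2+|\nabla h|^2/\lambda^2$, then $\|\nabla q\|\le C\lambda\|h\|^2$.
\end{lem}

\begin{proof}
Let $\mathsf m:\cH_\ell\otimes\cH_\ell\to L^2(S^2)$ be multiplication, where $\cH_\ell$ carries the norm $\|\cdot\|$. The operator $\mathsf m\mathsf m^*$ has kernel $n^2P_\ell(x\cdot x')^2$. By Adams' formula \cite{Ad}, it acts on $\cH_L$, for even $L\le2\ell$, as
\[
\varsigma_L=\frac{n^2}2\int_{-1}^1P_\ell^2P_L=\frac{n^2c_{L/2}^2\,c_{\ell-L/2}}{(2\ell+L+1)\,c_{\ell+L/2}}\le\frac{C\ell^{3/2}}{(L+1)(2\ell-L+1)^{1/2}},
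\]
and it vanishes in the other degrees. The components of $h^2$ therefore satisfy
\[
\sum_L\|(h^2)_L\|^2/\varsigma_L\le\|h\|^4 .
\]
Now $q=2h^2+\Delta_{S^2}(h^2)/(2\lambda^2)$. In degree $L$, this multiplies $(h^2)_L$ by $2-L(L+1)/(2\lambda^2)$, which is $O((2\ell-L+1)/\ell)$. Hence
\[
\lambda^{-2}\|\nabla q\|^2\le C\max_L\frac{L^2(2\ell-L+1)^2\varsigma_L}{\ell^4}\,\|h\|^4\le C\|h\|^4 .\qedhere
\]
\end{proof}

\begin{lem}\label{plane}
For every $\beta>0$ and every $h\in\cH_\ell$,
\[
1-\tfrac2{45}\|h\|^2-C\|h\|^3\le\cF_\ell(1,h)\le1+\beta\|h\|^2+C_\beta\|h\|^3,
\]
with constants independent of $\ell$.
\end{lem}

\begin{proof}
The variable $|z+\Gamma_0^{1/2}g|^2$ has a Gamma law whose shape is one plus a Poisson variable of mean $|z|^2$. Hence $\Phi(\Gamma_0;y,z)=\Psi(y,y^2+|z|^2)$, where
\[
\Psi(y,q)=e^{-q}e^{y^2/2}\sum_{j\ge0}(2j+1)c_j\frac{(q-y^2)^j}{j!}.
\]
This is an entire function of $y^2$ and $q$. We first estimate its average over the phase of a plane wave, and then compare $\Psi$ with that average.

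\emph{Step 1.} The mean of $\cos^{2i}\phi\,\sin^{2j}\phi$ is $i!\,j!\,c_ic_j/(i+j)!$. Therefore
\[
\overline\Psi(q):=\frac1\pi\int_0^\pi\Psi(\sqrt q\cos\phi,q)\,d\phi=e^{-q}\sum_{m\ge0}\alpha_m\frac{q^m}{m!},\qquad
\alpha_m=\sum_{i+j=m}2^{-i}c_i\,(2j+1)c_j^2 .
\]
We have $\alpha_0=\alpha_1=1$, $\alpha_2=\frac{63}{64}$, $\alpha_3=\frac{31}{32}$ and $0.95<\alpha_4<0.96$. The sequence $(2j+1)c_j^2=1,\frac34,\frac{45}{64},\dots$ decreases to $2/\pi$. The sequence $2^{-i}c_i$ is decreasing and has sum $\sqrt2$. For $m\ge5$ it follows that
\[
\frac89<\frac2\pi\sum_{i=0}^52^{-i}c_i\le\alpha_m\le\frac{45}{64}\sqrt2+\frac3{64}\,2^{-4}c_4+\frac{19}{64}\,2^{-5}c_5<1 .
\]
Thus $1-m/45\le\alpha_m\le1$ for every $m$, and
\begin{equation}\label{avg}
1-q/45\le\overline\Psi(q)\le1 .
\end{equation}

\emph{Step 2.} For a function $\chi(y,q)$, set $\mathsf D\chi=(q-y^2)\partial_y\chi-y\chi$. Define
\[
\chi_0=0,\qquad\chi_j=\frac{2j-1}{2j}\,q\,\chi_{j-1}-\frac{y^{2j-1}}{2j}.
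\]
By induction, $\mathsf D\chi_j=y^{2j}-c_jq^j$, and the absolute values of the coefficients of $\chi_j$ sum to at most one. Expanding $\Psi$ in powers of $y^2$, we obtain an entire function $\chi$ with $\mathsf D\chi=\Psi-\overline\Psi$.

Let $\zeta(q)$ be a smooth, compactly supported cutoff with values in $[0,1]$, equal to $1$ on $[0,q_0]$, where $q_0\ge45$. Evaluate all functions at $y=h$ and $q=h^2+|\nabla h|^2/\lambda^2$. The eigenvalue equation gives
\[
\lambda^{-2}\operatorname{div}(\zeta\chi\nabla h)=\zeta\,(\Psi-\overline\Psi)+\lambda^{-2}\partial_q(\zeta\chi)\,\nabla q\cdot\nabla h .
\]
The function $\partial_q(\zeta\chi)$ is bounded on $\{y^2\le q\}$. We integrate over the sphere and use Lemma \ref{null}, together with $\|\nabla h\|=\lambda\|h\|$, to get
\[
\cF_\ell(1,h)=\int\big(\zeta\overline\Psi+(1-\zeta)\Psi\big)+O_{q_0}(\|h\|^3).
\]
Where $q\ge q_0$, we have $1-q/45\le0\le\Psi\le C\sqrt q$. Since $\int q=2\|h\|^2$, the lower bound follows from (\ref{avg}) with $q_0=45$. The upper bound follows from (\ref{avg}) with $q_0$ large in terms of $\beta$.
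\end{proof}

\end{document}
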